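\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\K}{\mathbb K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\spn}{\operatorname{span}}

\title[Minimal hypersurfaces of prescribed topology]{Embedded minimal hypersurfaces in $\R^{n+1}$ of prescribed topology\\ by stacking hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge5$ and let $Y$ be any connected sum of products of two spheres. We construct complete embedded minimal hypersurfaces in $\R^{n+1}$, of finite total curvature and with finite symmetry group, which are diffeomorphic to $Y$ with finitely many points removed. The number of ends can be made arbitrarily large, even when $Y=\Sph^n$. For $n\ge4$ and any closed submanifold $\Gamma\subset\R^{n-1}$ of dimension at most $n-3$, we also construct such a hypersurface whose compactification has the double of the exterior of $\Gamma$ in $\Sph^n$ as a connected summand. In particular, for $n\ge6$ arbitrary torsion occurs in the homology, in every degree from $2$ to $n-3$. This answers the Euclidean case of a question of Yau with control of the topology, and the Euclidean counterpart of a question of Hsiang. The hypersurfaces consist of nearly parallel sheets joined by catenoidal bridges along submanifolds, and the gluing theorem requires no continuous symmetry.
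\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The historic framework in high dimensions}

A complete embedded minimal hypersurface $M\subset\R^{n+1}$, $n\ge3$, has \emph{finite total curvature} if $\int_M|A|^n<\infty$. It then has finitely many ends, asymptotic to parallel hyperplanes \cite{An,Sc}. Thus $M$ is the complement of a finite set in a closed manifold $\overline M$, its \emph{compactification}.

Little is known about which $\overline M$ occur. The only connected example with two ends is the catenoid \cite{Sc}. Fakhi and Pacard \cite{FP} constructed immersed examples with many ends, and Coutant \cite{Co} constructed embedded ones; see also \cite{AM}. These constructions join hyperplanes by necks concentrated at points. Their compactifications are therefore spheres or connected sums of copies of $\Sph^1\times\Sph^{n-1}$, and we know of no published embedded example of another type. We are guided by two questions, which we paraphrase.

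\begin{question}[Yau {\cite[Problem 32]{Yau}}]\label{Q:yau}
Is there an effective method for producing complete minimal hypersurfaces of finite topology, in Euclidean space or in the sphere, which have no continuous symmetries?
\end{question}

\begin{question}[Hsiang {\cite[Problem 6]{Hs}}]\label{Q:hsiang}
Is every connected sum of products of spheres diffeomorphic to an embedded minimal hypersurface of the round sphere?
\end{question}

Kapouleas and Zou \cite{KZ} answered the first question in $\Sph^4$ by doubling the equator, and realized in this way the sums of $m^2-1$ copies of $\Sph^1\times\Sph^2$ for large $m$. Further topological types in spheres have since been found with the help of continuous symmetries \cite{Ko,FT,Wa}. Bridges at points, as in \cite{KZ}, add only handles of index one. The purpose of this article is to add handles of higher index, in a prescribed way and without continuous symmetry.

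\subsection*{The historic framework for $n=2$ and gluing constructions}

In $\R^3$ there are embedded examples of finite total curvature of every genus; see the survey \cite{HK}. The topology does restrict the ends, however. By the theorem of L\'opez and Ros \cite{LR}, the only examples of genus zero are the plane and the catenoid.

Examples with many ends were obtained by Kapouleas \cite{K97} through desingularization, and by Traizet \cite{Tr} by joining parallel planes with small necks at balanced configurations of points. Our construction is closest to those of Traizet and Coutant. We also borrow the viewpoint of Linearized Doubling (LD) from \cite{K17,KZ}: the sheets are first described by singular solutions of the linearized equation, and the bridges are then fitted to the singularities.

\subsection*{Brief discussion of the results and the construction}

We prove the following.

\begin{enumerate}[(A)]
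\item (Theorem \ref{T:sums}.) For $n\ge5$, every connected sum of products $\Sph^p\times\Sph^{n-p}$ is the compactification of complete embedded minimal hypersurfaces in $\R^{n+1}$ with finite total curvature, finite symmetry group, and arbitrarily many ends. No auxiliary summands are needed.
\item (Theorem \ref{T:any}.) For $n\ge4$ and every closed submanifold $\Gamma\subset\R^{n-1}$ with $1\le\dim\Gamma\le n-3$, there is such a hypersurface whose compactification has the double of the exterior of $\Gamma$ in $\Sph^n$ as a connected summand. Consequently the homology of an arbitrary finite polyhedron in $\R^{n-2}$, shifted by one degree, occurs as a direct summand of $H_*(\overline M)$.
\end{enumerate}

Both statements answer the Euclidean case of Question \ref{Q:yau} with control of the topology. Statement (A) is the Euclidean counterpart of Question \ref{Q:hsiang} for products of two spheres. It includes the empty sum $\Sph^n$, so the L\'opez--Ros theorem has no analogue for $n\ge5$. We do not construct closed hypersurfaces here, and Question \ref{Q:hsiang} in the sphere is not settled by this article.

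Both results come from one gluing theorem, Theorem \ref{T:glue}. Its input is a \emph{tower}: a sequence of submanifolds $\Gamma_1,\dots,\Gamma_L\subset\R^n$ of codimensions $k_j\ge3$, each of which is a nondegenerate minimal submanifold for a conformal metric built from the Newtonian potential of its predecessor. Its output has $L+1$ sheets. The $j$-th consecutive pair is joined along $\Gamma_j$ by a bundle of small $k_j$-dimensional catenoids.

\subsection*{Outline of strategy and main ideas}

A bridge of size $\e$ and codimension $k$ bends the sheet below it by an amount of order $\e^{k-1}$. We place the next sheet at a distance of that order. Each bridge then feels its predecessor, while its own effect on the predecessor is of lower order. The balancing conditions become triangular, and towers can be built one layer at a time. This is the source of the topological flexibility.

The analytic difficulty is that the catenoid is unstable. Along a submanifold of positive dimension this instability produces eigenvalues of the Jacobi operator which cross zero more and more often as $\e\to0$. We follow the general plan of Malchiodi--Montenegro \cite{MM}, Mazzeo--Pacard \cite{MP}, and Mahmoudi--Mazzeo--Pacard \cite{MMP} for such resonances. We construct approximate solutions to arbitrarily high order, and then choose $\e$ so that the spectrum has a gap of polynomial size at zero.

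The gap is obtained by showing that small eigenvalues move monotonically with $\e$. Here we use the approximate solutions a second time. By duality they show that an eigenfunction with a very small eigenvalue is almost orthogonal to all slowly varying functions. It must then oscillate along the bridges, and this determines the sign of the derivative of the eigenvalue.

\subsection*{Organization of the presentation}

Sections \ref{S:flat} and \ref{S:cat} contain the linear theory on the sheets and on the bridges. Towers are defined and constructed in Section \ref{S:LD}. The approximate solutions are built in Section \ref{S:init}, and the spectral gap is established in Section \ref{S:lin}. The main theorems are stated and proved in Section \ref{S:main}.

\subsection*{General notation and conventions}

Throughout $n\ge4$, points of $\R^{n+1}$ are written $(x,z)\in\R^n\times\R$, and $\jx=(1+|x|^2)^{1/2}$. A \emph{submanifold} of $\R^n$ is smooth, closed, embedded, and of constant dimension; it may be disconnected or finite. Its mean curvature vector is $H_\Gamma$, and $\Nc(\Gamma)$ is a small open tubular neighborhood. The scalar mean curvature $H$ of a hypersurface is normalized so that its normal variation is given by $\Lc=\Delta+|A|^2$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set $\delta_\infty=n-\frac52$.

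\begin{definition}[Estimates]\label{D:O}
Our objects depend on a small $\e>0$ and on a smooth, $C^2$-small, normal displacement $X$ of some fixed submanifolds. In each setting we specify \emph{admissible derivatives}; these include $\e\partial_\e$ and the derivatives with respect to $X$ in smooth directions. For $\omega>0$ we write $f=O(\omega)$ if
\[
|\mathcal Df|\le C\e^{-s}\omega
\]
for every $s>0$ and every composition $\mathcal D$ of admissible derivatives. Here $C$ depends on $s$, on $\mathcal D$, and on finitely many derivatives of $X$ and of the directions.
\end{definition}

Thus $O(\cdot)$ controls all derivatives but allows an arbitrarily small loss of a power of $\e$. By contrast, $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\e$. The letter $\alpha$ denotes a positive exponent, which may be decreased finitely many times.

\section{Linear theory on $\R^n$}\label{S:flat}

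Let $\Gamma\subset\R^n$ be a submanifold of codimension $k\ge3$, or a disjoint union of two such submanifolds. Let $\rho$ be a smooth positive function on its complement which equals the distance to $\Gamma$ near $\Gamma$ and equals $|x|$ near infinity. The admissible derivatives are $\e\partial_\e$, the smooth vector fields $V$ tangent to $\Gamma$ with $|\nabla^mV|\lesssim\jx^{1-m}$, and the operators $\partial_s+V$. In the last case $s$ parametrizes a variation of $X$, and $V$ is a compactly supported extension of the velocity of $\Gamma$. We write $\Delta^{-1}$ for convolution with the Newtonian kernel $E$.

\begin{lemma}\label{L:newton}
Suppose that $f=O((\rho+\varrho)^{-2-\delta})$ near each of the submanifolds making up $\Gamma$, where $0<\delta<k-2$ and $0\le\varrho\le1$ may depend on the submanifold. Suppose also that $f=O(\rho^{-2-\delta_\infty})$ away from $\Gamma$. Then $\Delta^{-1}f=O((\rho+\varrho)^{-\delta})$ near $\Gamma$, and $\Delta^{-1}f=O(\rho^{-\delta_\infty})$ away from $\Gamma$.
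\end{lemma}

\begin{proof}
Integrating $|x-x'|^{2-n}$ over the directions along $\Gamma$ gives at most a multiple of $|v-v'|^{2-k}$ in the normal variables. The pointwise bound near $\Gamma$ thus reduces to the elementary inequality
\[
\int_{\R^k}|v-v'|^{2-k}(|v'|+\varrho)^{-2-\delta}dv'\lesssim(|v|+\varrho)^{-\delta}.
\]
The same inequality in $\R^n$ applies at infinity, since $0<\delta_\infty<n-2$. For the derivatives we use
\[
V(E*f)(x)=E*(Vf+f\operatorname{div}V)(x)+\int\big((V_x+V_{x'})E(x-x')\big)f(x')\,dx',
\]
and the analogous identity for $\partial_s+V$. Applying any number of operators $V_x+V_{x'}$ to $E(x-x')$ gives a kernel bounded by $C|x-x'|^{2-n}$. The lemma follows by induction.
\end{proof}

\begin{corollary}\label{C:pot}
Let $\Gamma$ have codimension $k$, let $m\in C^\infty(\Gamma)$, and let $U$ be the decaying solution of $-\Delta U=|\Sph^{k-1}|\,m\,\mathcal H^{n-k}|_\Gamma$. Then near $\Gamma$, with $y$ the nearest point,
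\[
U=\frac{m(y)}{k-2}\,\rho^{2-k}+O(\rho^{3-k-s})\qquad\text{for every }s>0 .
\]
\end{corollary}

\begin{proof}
Cut off the first term and subtract it from $U$. The distributional Laplacian of the difference is a function which is $O(\rho^{1-k})$. Apply Lemma \ref{L:newton} with $\delta=k-3+s$ for small $s$.
\end{proof}

\section{Catenoidal bridges}\label{S:cat}

\subsection*{The catenoid}

For $k\ge3$ the unit catenoid $\K\subset\R^k\times\R$ consists of the points $\xi=(\xi',\xi_z)$ with $R:=|\xi'|\ge1$ and $\xi_z=\pm(T-\tau(R))$, where
\[
\tau(R)=\int_R^\infty\frac{ds}{\sqrt{s^{2k-2}-1}}=\frac{R^{2-k}}{k-2}\big(1+O(R^{2-2k})\big),\qquad T=T_k=\tau(1).
\]
Its unit normal $\nu_\K=(\nu',\nu_z)$ is chosen to point upward on the upper end. Then $\nu'=-R^{-k}\xi'$ and $|A_\K|^2=k(k-1)R^{-2k}$. On each half the area element is $R^{k-1}|\nu_z|^{-1}dR\,d\theta$, and so
\[
\int_\K\nu'\otimes\nu'=\beta_k\,\mathrm{Id},\qquad \beta_k:=\frac{2T|\Sph^{k-1}|}{k}.
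\]
Let $\zeta$ be the multiple of $\chi(R)\nu'$ for which $\int_\K\zeta\otimes\nu'=\beta_k\mathrm{Id}$. We write $Q_\K(v)=\int_\K|\nabla v|^2-|A_\K|^2v^2$. Since $k\ge3$, Hardy's inequality $\int v^2R^{-2}\lesssim\int|\nabla v|^2$ holds on $\K$.

By \cite{TZ} the catenoid has Morse index one. Let $e_0$ be the $L^2$-normalized eigenfunction with $\Lc_\K e_0=\kappa_0e_0$ and $\kappa_0>0$. It is rotationally invariant and decays exponentially.

\begin{lemma}\label{L:cat}
\begin{enumerate}[(i)]
\item Let $0<\delta<k-2$ and $f=O(R^{-2-\delta})$, with $R\nabla$ admissible. There are unique $w=O(R^{-\delta})$ and $\lambda\in\R^k$ such that $\Lc_\K w=f+\lambda\cdot\zeta$ and $\int w\zeta=0$. The map $f\mapsto(w,\lambda)$ is linear, bounded, $\mathrm O(k)$-equivariant, and independent of $\delta$.
\item If $v$ has compact support and $\Xi=\beta_k^{-1}\int v\zeta$, then
\[
\int_\K|\nabla(v-\Xi\cdot\nu')|^2\lesssim Q_\K(v)+2\kappa_0\Big(\int_\K ve_0\Big)^2 .
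\]
\end{enumerate}
\end{lemma}

\begin{proof}
Separate variables. The rotationally invariant Jacobi fields are spanned by $\nu_z$ and $\xi\cdot\nu_\K$, whose limits at the two ends are $(1,-1)$ and $(T,T)$. In the first harmonics the Jacobi fields are the components of $\nu'$ and the linearly growing fields of rotations. The profile $R^{1-k}$ of $\nu'$ is positive, so by comparison there are no decaying Jacobi fields in higher harmonics. The decaying Jacobi fields are therefore the functions $e\cdot\nu'$, $e\in\R^k$.

In the weighted H\"older spaces corresponding to (i), $\Lc_\K$ is a compact perturbation of the invertible Laplacian. Its range is the annihilator of the decaying Jacobi fields. With Schauder estimates this gives (i).

Because the index is one, the right side of (ii) is a nonnegative form on $\dot H^1(\K)$ with null space $\{e\cdot\nu'\}$. It differs from the Dirichlet form by a compact form. It is therefore coercive on the complement $\{\int v\zeta=0\}$ of its null space, which is (ii).
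\end{proof}

\subsection*{Bridges along a submanifold}

Let $\Gamma\subset\R^n$ have codimension $k$. Consider the bundle over $\Gamma$ whose fibre at $y$ is $\K\subset T_y^\perp\Gamma\times\R$, and let $\nabla^H$ be the horizontal derivative defined by the normal connection. Normal bundles of nearby submanifolds are identified by the fibrewise isometries closest to the identity. The admissible derivatives on this bundle are $\nabla^H$ along smooth vector fields of $\Gamma$, $R\nabla_\xi$, and the parameter derivatives at fixed $(y,\xi)$.

Let $\eta$ be a positive power of $\e$. Let $a=\eta\hat a(y)$, where $\hat a$ differs by $O(\e^\alpha)$ from a smooth positive function independent of $\e$. For a constant $\underline z$ define
\begin{equation}\label{E:tube}
\iota^0(y,\xi)=\big(y+a\xi',\ \underline z+a(T+\xi_z)\big),\qquad \rho:=aR<3r_0 ,
\end{equation}
where $r_0$ is a small constant. On each end the admissible derivatives just defined generate the same operators as those of Section \ref{S:flat}.

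\begin{lemma}\label{L:tube}
Let $\iota=\iota^0+O(\eta\rho)$. The metric induced by $\iota$ is $g_\Gamma+a^2g_\K$ up to a relative error $O(\rho)$. Moreover
\begin{gather*}
\nu=\nu_\K+O(\eta),\qquad |A|^2=a^{-2}|A_\K|^2+O(\rho^{-1}),\\
H=H_\Gamma\cdot\nu'+a^{-2}\Lc_\K\big((\iota-\iota^0)\cdot\nu_\K\big)+O(\rho).
\end{gather*}
In particular $\Lc w=a^{-2}\Lc_\K w+O(\rho^{-1}\omega)$ whenever $w=O(\omega)$.
\end{lemma}

\begin{proof}
Consider first $\iota^0$. Its horizontal derivative along a unit vector $e$ of $\Gamma$ is $e+O(\rho)$. The $\nu_\K$-component of this derivative is $\partial_ea\,(\xi\cdot\nu_\K+T\nu_z)=O(\eta)$. This gives the statements about the metric and the normal.

The second fundamental form has fibre block $aA_\K(1+O(\eta^2))$, mixed block $O(1)$ in unit directions, and horizontal block $A_\Gamma\cdot\nu'+O(\rho)$. The inverse metric has mixed block $O(\rho)$, and its fibre block has relative error $O(\rho^2)$. Since $A_\K$ is trace free, we obtain $H=H_\Gamma\cdot\nu'+O(\rho)$ and the formula for $|A|^2$.

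A displacement of size $O(\eta\rho)$ changes the metric and the normal by $O(\eta)$, and $A$ by $O(\eta/\rho)$. It changes $H$ by $\Lc$ of its normal component, plus a tangential term $O(\eta)$ and a quadratic term $O(\eta^2/\rho)$. As $\eta\lesssim\rho$, the lemma follows.
\end{proof}

\section{LD solutions and towers}\label{S:LD}

\subsection*{Towers}

Let $G\subset\mathrm O(n)$ be a finite group.

\begin{definition}\label{D:tower}
A \emph{tower} consists of constants $c_1=1$ and $c_2,\dots,c_L>0$, together with nonempty $G$-invariant submanifolds $\Gamma_1=\{0\},\Gamma_2,\dots,\Gamma_L$ of $\R^n$, called \emph{layers}. The layers have codimensions $k_j\ge3$ and satisfy $\Gamma_j\cap\Gamma_{j+1}=\emptyset$. The \emph{LD solutions} $U_j$, which decay at infinity, and the \emph{gaps} $u_j$ are defined by $U_0=0$ and
\[
u_j=c_j+U_{j-1},\qquad -\Delta U_j=|\Sph^{k_j-1}|\Big(\frac{u_j}{2T_{k_j}}\Big)^{k_j-1}\mathcal H^{n-k_j}|_{\Gamma_j}.
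\]
The \emph{force} on $\Gamma_j$ is the normal field
\[
F_j=H_{\Gamma_j}-k_j\nabla^\perp\log u_j .
\]
The tower is \emph{nondegenerate} if all $F_j$ vanish and, for $j\ge2$, the linearization of $F_j$ with respect to $\Gamma_j$ is injective on $G$-invariant normal fields.
\end{definition}

The equation $F_j=0$ says that $\Gamma_j$ is critical for $\int_\Gamma u_j^{k_j}$. For a finite layer it says that $\Gamma_j$ consists of critical points of $U_{j-1}$, a condition independent of $c_j$.

Displacing the layers by normal fields $X=(X_2,\dots,X_L)$ defines $F(X)=(F_2,\dots,F_L)$. Since $F_j$ depends only on the first $j$ layers, $DF(0)$ is triangular. Its diagonal entries are elliptic and symmetric for the weights $u_j^{k_j}$. For a nondegenerate tower $DF(0)$ is therefore invertible on smooth $G$-invariant fields.

\subsection*{Small spheres}

\begin{lemma}\label{L:sphere}
Let $G$ be generated by coordinate reflections. Consider a nondegenerate tower with last layer $\Gamma$, of codimension $l$, and last LD solution $U$. Let $x_0\in\Gamma$ lie on a coordinate axis $\ell$, and assume that $G$ contains all coordinate reflections fixing $\ell$. Let $E$ be a coordinate subspace with $\ell\subset E\subset T^\perp_{x_0}\Gamma$ and $\dim E=q+1$, where $1\le q\le n-3$.

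For all large $c$ there is a $q$-sphere $\Sigma\subset E$ which is a critical point of $\int(c+U)^{n-q}$, invariant under the stabilizer of $x_0$ and nondegenerate among invariant variations. As $c\to\infty$, $(\Sigma-x_0)/r$ converges smoothly to the unit sphere of $E$, where $r=C(m(x_0)/c)^{1/(l-2)}$ and $m$ is the density of $U$ in Corollary \ref{C:pot}.

Any $G$-invariant disjoint union of such $q$-spheres may be added to the tower as a new layer. If they are centred at distinct points, then the new LD solution has a critical point on $\ell$ within $o(r)$ of $x_0$, which is nondegenerate along $\ell$.
\end{lemma}

\begin{proof}
Translate $x_0$ to the origin and dilate by $1/r$. By Corollary \ref{C:pot}, $1+U/c$ converges smoothly near the unit sphere of $E$ to $1+C'|x^\perp|^{2-l}$, where $x^\perp$ is the component in $T^\perp_{x_0}\Gamma$.

An invariant submanifold near this sphere lies in $E$, because each reflection in a direction orthogonal to $E$ fixes the sphere pointwise. It is thus a radial graph $|x|=e^{s}$ over $\Sph^q$. The limit functional is
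\[
\int_{\Sph^q}e^{\Phi(s)}\sqrt{1+|\nabla s|^2},\qquad\Phi(s)=qs+(n-q)\log\big(1+C'e^{(2-l)s}\big).
\]
The function $\Phi$ is strictly convex, and $\Phi'$ increases from $q-(n-q)(l-2)$ to $q$. The first number is negative, since $q\le l-1<3(l-2)$. So $\Phi$ has one critical point, which we place at $s=0$ by the choice of $C$. The second variation there is positive definite, and the implicit function theorem gives $\Sigma$.

After the same dilation and a normalization, the new LD solution converges near the origin to $\int_{\Sph^q}|x-\theta|^{2-n}d\theta$. The restriction of this function to $E$ is radial, and its Laplacian at $0$ is $(n-2)(n-q-1)|\Sph^q|>0$. Hence $0$ is a nondegenerate minimum along $\ell$, and it persists. By symmetry it is a critical point in $\R^n$.
\end{proof}

We call this critical point the \emph{centre} of $\Sigma$; centres may serve as the next layer. The sphere $\Sigma$ meets $\ell$ at two points, where its normal space is $\ell\oplus E^\perp$. The lemma can therefore be applied again at these points. When $E=T^\perp_{x_0}\Gamma$, the sphere $\Sigma$ is a meridian of $\Gamma$.

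\subsection*{Towers with a prescribed last layer}

In this subsection $G$ is generated by all $n$ coordinate reflections, $d=n-1$, and $\R^d=\{x_n=0\}$. Let $\mathcal A$ be the union of the first $d$ coordinate axes with the origin removed.

A finite $G$-invariant set $P\subset\R^d$ is \emph{attainable} if it is the last layer of a nondegenerate tower. It is \emph{approximable} if it is a limit of attainable sets of the same cardinality. Nonempty invariant subsets of attainable sets are attainable.

If $P$ is attainable, we may take the last constant $c_L$ as large as we wish. The last LD solution is then, up to a factor, arbitrarily close to
\[
V_P=\sum_{p\in P}|x-p|^{2-n}.
\]
Consequently, if $P$ is approximable, so is every invariant set of critical points of $V_P$ which are nondegenerate among invariant variations.

\begin{lemma}\label{L:points}
There is an open ball $\Omega\subset\R^d$, on which the first $d$ coordinates are positive, such that every nonempty finite $G$-invariant subset of $\mathcal A\cup G\Omega$ is approximable.
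\end{lemma}

\begin{proof}
\emph{Step 1: subsets of $\mathcal A$.} Starting from $\{0\}$ we add three layers by Lemma \ref{L:sphere}. The first consists of circles in the planes $\spn(e_1,e_2),\spn(e_3,e_4),\dots$, as many as are needed to include $e_1,\dots,e_d$. The second consists of much smaller circles about the points where these meet $\mathcal A$. The third consists of the centres of the smaller circles. We obtain an attainable set with a point on each half-axis of $\mathcal A$.

Three such layers can be added to any attainable $P\subset\mathcal A$, starting with one circle of radius $r(1+o(1))$ about each $p\in P$. This replaces $p$ by one or both of the points $p\pm re+o(r)$, where $e$ is the direction of the axis through $p$. The choice can be made freely on each orbit. The number $r$ may be any small number, and the $o(r)$ is uniform while $P$ stays in a compact set of configurations of distinct points.

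By taking both points, and passing to subsets, we can prescribe the number of points on each half-axis. By taking one, we can move each orbit by about $r$ in either direction. Two invariant configurations with the same numbers of points are joined by a path of such configurations, and finitely many moves follow this path to within $3r$. So all nonempty finite invariant subsets of $\mathcal A$ are approximable.

\emph{Step 2: a critical point off the axes.} For $i\le d$ let $V_i=|x-e_i|^{2-n}+|x+e_i|^{2-n}$. For positive weights $w$ let
\[
V_w=w_0|x|^{2-n}+\sum_{i=1}^dw_iV_i .
\]
The expansion in Gegenbauer polynomials gives, for small $x\in\R^d$,
\begin{gather*}
V_i=2+(n-2)(nx_i^2-|x|^2)+O(|x|^4),\\
\sum_{i=1}^dV_i=2d+(n-2)|x|^2+C_1\sum_{i=1}^dx_i^4+C_2|x|^4+O(|x|^6),\qquad C_1>0 .
\end{gather*}
Let $q_0=s(e_1+\dots+e_d)$ with $s$ small, and let $w_1=\dots=w_d=1$. Choose $w_0>0$ so that the radial derivative of $V_w$ vanishes at $q_0$. By permutation symmetry $q_0$ is then a critical point, and its Hessian in $\R^d$ has one radial and one tangential eigenvalue. The radial eigenvalue is $2n(n-2)+O(s^2)>0$. The tangential one is positive because $\sum x_i^4$ has a nondegenerate minimum on the sphere at the diagonal.

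The vectors $\nabla V_i(q_0)=2(n-2)s\,(ne_i-e_1-\dots-e_d)+O(s^3)$ form a basis of $\R^d$, because $d\ne n$. By the inverse function theorem, every $q$ in a small ball $\Omega$ about $q_0$ is a nondegenerate critical point of $V_w$ for some positive $w$, and is its only critical point in $\Omega$. After shrinking $\Omega$, this remains true when the pole at the origin is replaced by two poles of half the weight at $\pm s'e_1$, with $s'$ small. We make this replacement, so that all poles of $V_w$ lie in $\mathcal A$.

\emph{Step 3: induction on the number of orbits in $G\Omega$.} We show that $P\cup Gq$ is approximable, where $q\in\Omega$ and $P\subset\mathcal A\cup G\Omega$ is disjoint from $Gq$. Choose $V_w$ for $q$. After an arbitrarily small change of $P\cap\mathcal A$, the set $P$ contains no pole and no critical point of $V_w$.

For large $J$ let $P_J\subset\mathcal A$ be an invariant set with $\lfloor Jw\rfloor$ distinct points within $o(1)$ of each pole of weight $w$. By the inductive hypothesis $P\cup P_J$ is approximable. Away from $P$ and the poles, $J^{-1}V_{P\cup P_J}$ converges smoothly to $V_w$, so it has a nondegenerate critical point near $q$.

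Near $p\in P$, dilate by $J^{1/(n-1)}$, subtract a constant, and normalize. The function then converges to $\nabla V_w(p)\cdot x+|x|^{2-n}$, which has exactly one critical point, and this point is nondegenerate. So $V_{P\cup P_J}$ has a nondegenerate critical point within $o(1)$ of $p$, fixed by the stabilizer of $p$. Letting $J\to\infty$ shows that $P\cup Gq$ is approximable.
\end{proof}

\begin{proposition}\label{P:any}
Let $\Gamma\subset\Omega$ be a submanifold with $1\le\dim\Gamma\le n-3$. There is a nondegenerate tower whose last layer is isotopic to $G\Gamma$ within $G\Omega$, and whose preceding layer is a finite set affinely spanning $\R^d$.
\end{proposition}

\begin{proof}
Let $k=n-\dim\Gamma$, so that $\Gamma$ has codimension $k-1\ge2$ in $\R^d$. Let $\mu_t$ be Hausdorff measure on $\{x\in\R^d:\operatorname{dist}(x,G\Gamma)=t\}$, and let $V_t=\int|x-x'|^{2-n}d\mu_t(x')$. Dilate by $1/t$ about any point of $\Gamma$, and let $v\in\R^{k-1}$ be the normal variable in $\R^d$. By dominated convergence, as $t\to0$, $V_t$ converges smoothly on $|v|\le\frac12$ to
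\[
V_0(v)=C\int_{\Sph^{k-2}}|v-\theta|^{2-k}d\theta .
\]
This function is radial and $\Delta_vV_0(0)=C(k-2)|\Sph^{k-2}|>0$. Its Hessian at $0$ is thus a positive multiple of the identity.

Consider the equation $H_{\Gamma'}=k\nabla^\perp\log(1+V_t)$ for normal graphs $\Gamma'\subset\R^d$ over $\Gamma$, in the dilated picture. At the zero section its error is $o(1)$. Its linearization is $\Delta^\perp-\kappa+o(1)$, where $\Delta^\perp$ is the normal Laplacian of $\Gamma/t$ and $\kappa>0$ is a constant. By the maximum principle and Schauder estimates, this operator is invertible on $C^{2,1/2}$ uniformly in $t$. So for small $t$ there is a nondegenerate solution $\Gamma'$ within $o(t)$ of $\Gamma$.

Fix such a $t$. Near $G\Gamma'$, the function $V_t$ is a smooth limit of positive multiples of functions $V_P$, with $P\subset G\Omega$ finite, invariant, and affinely spanning $\R^d$. By Lemma \ref{L:points} we may take $P$ attainable. With a suitable constant $c$, the next gap is then close to a multiple of $1+V_t$, and the solution persists. Invariant variations of $G\Gamma'$ stay in $\R^d$, so the resulting tower is nondegenerate.
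\end{proof}

\section{The initial hypersurfaces}\label{S:init}

Fix a nondegenerate tower and set
\[
\e_1=\e,\qquad\e_{j+1}=\e_j^{k_j-1},\qquad z_0=0,\qquad z_j=z_{j-1}-c_j\e_j .
\]
Let $X=(X_2,\dots,X_L)$ be a displacement, not necessarily invariant. In this section $\Gamma_j,u_j,U_j,F_j$ refer to the displaced layers. We fix $r_0$ so small that the $4r_0$-tubes of consecutive layers are embedded and disjoint. All our choices will commute with $G$.

\subsection*{Stacks and an approximate inverse}

\begin{definition}\label{D:stack}
A \emph{$j$-stack} is an embedded hypersurface which is the union of bridges $B_1,\dots,B_j$ and sheets $S_0,\dots,S_j$ as follows.
\begin{enumerate}[(a)]
\item $B_i$ is parametrized by $\iota_i^0+O(\e_i\rho)$, where the error is vertical for $R\ge3$. Here $\iota^0_i$ is the map \eqref{E:tube} over $\Gamma_i$, with $\underline z=z_i$ and $a=\e_i\big(u_i/2T_{k_i}+O(\e^\alpha)\big)$.
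\item $S_i$ is the graph of a function $h_i=z_i+O(\e\jx^{-\delta_\infty})$ over the complement of the $2r_0$-tubes of the adjacent layers. These are $\Gamma_i$ if $i\ge1$, and $\Gamma_{i+1}$ if $i<j$.
\end{enumerate}
The sheet $S_i$ overlaps the lower end of $B_i$ and the upper end of $B_{i+1}$, and we extend $h_i$ over these ends to $R\ge3$.
\end{definition}

We extend $\rho$ to a stack so that it is comparable to $\jx$ on the sheets, and we write $\zeta_i$ for the function $\zeta$ on $B_i$. Given $\delta=(\delta_1,\dots,\delta_j)$ with $0<\delta_i<k_i-2$, let $\omega_\delta$ be a weight comparable to $\rho^{-\delta_i}$ on $B_i$ and to $\rho^{-\delta_\infty}$ on the sheets.

\begin{lemma}\label{L:param}
On a stack there is a linear map $f\mapsto(w,\lambda_1,\dots,\lambda_j)$, where $\lambda_i$ is a normal field on $\Gamma_i$, with the following property. For every $\delta$ there is $\alpha>0$ such that, if $f=O(\rho^{-2}\omega_\delta)$, then
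\[
w=O(\omega_\delta),\qquad\lambda_i=O(\e_i^{-2-\delta_i}),\qquad\Lc w-f-\sum_i\lambda_i\cdot\zeta_i=O(\e^\alpha\rho^{-2}\omega_\delta).
\]
\end{lemma}

\begin{proof}
On $B_i$ let $f_i=\chi(\rho/\e_i^{1/2})f$. Solve $a^{-2}\Lc_\K w_i=f_i+\lambda_i\cdot\zeta_i$ on each fibre by Lemma \ref{L:cat}(i). The solution operator is fixed and equivariant, so it commutes with $\nabla^H$ and with the parameter derivatives.

Using the exponents $\delta_i$ and some $\delta'\in(\delta_i,k_i-2)$, we obtain the bound for $\lambda_i$ and
\[
w_i=O(\rho^{-\delta_i}),\qquad w_i=O\big(\e_i^{(\delta'-\delta_i)/2}\rho^{-\delta'}\big).
\]
Multiply $w_i$ by $\chi(\rho/\e_i^{1/4})$. Relative to $\rho^{-2}\omega_\delta$, the cutoff creates an error $O(\e_i^{(\delta'-\delta_i)/4})$. By Lemma \ref{L:tube}, replacing $a^{-2}\Lc_\K$ by $\Lc$ creates an error $O(\e_i^{1/4})$.

The remainder $f-\sum f_i$ is supported on the graphs of the functions $h_i$. On each graph apply $\Delta^{-1}$ in the variable $x$. By Lemma \ref{L:newton} the result is $O((\rho+\e_i^{1/2})^{-\delta_i})$ on $B_i$ and $O(\rho^{-\delta_\infty})$ on the sheets. Multiply it by $1-\chi(\rho/\e_i^{3/4})$ on each bridge. This cutoff creates a relative error $O(\e_i^{\delta_i/4})$. On the support the slopes are $O(\e^{1/4})$, so replacing $\Delta$ by $\Lc$ creates a relative error $O(\e^{1/4})$. Let $w$ be the sum of all these functions.
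\end{proof}

\subsection*{Approximate solutions of arbitrary order}

\begin{proposition}\label{P:formal}
For every large $N$ there is a family of $L$-stacks $M(\e,X)$, having embedded tubular neighborhoods of radius $\gtrsim\e_L$, with the following properties.
\begin{enumerate}[(i)]
\item $H=\sum_j\lambda_j\cdot\zeta_j+O(\e^N\jx^{-2-\delta_\infty})$, where $\lambda_j=F_j+O(\e^\alpha)$.
\item Let $Z$ be the normal velocity of the family when only $\Gamma_j$ is varied, with normal velocity $Y$. Then $Z=Y\cdot\nu'+O(\e_jR^{2-k_j})$ on $B_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $j$-stacks $M^j$ inductively, beginning with the hyperplane $M^0=\{z=0\}$. The stack $M^j$ depends only on the first $j$ layers and satisfies (i). It has a tubular neighborhood of radius $\gtrsim\e_j$, its lowest sheet is $S_j$, and
\begin{equation}\label{E:ind}
h_j=z_j+\e_{j+1}\big(U_j+O(\e^\alpha)\big)\ \text{ away from }\Gamma_j,\qquad M^j\subset\{z\ge z_j-o(\e_{j+1})\}.
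\end{equation}
Assume that $M^{j-1}$ is given. Write $k=k_j$, $\eta=\e_j$, and $h=h_{j-1}$.

\emph{Step 1: attaching a sheet.} On $\Gamma_j$ define $a$ by $2Ta(y)=h(y)-z_j$. By \eqref{E:ind}, $a$ has the form required in Definition \ref{D:stack}. Let $\theta$ be a smooth rotationally invariant function on $\K$ which vanishes on the lower half and equals $1$ on the upper end for $R\ge2$. Consider
\[
\iota^0_j(y,\xi)+\theta(\xi)\big(h(y+a\xi')-h(y)\big)e_z .
\]
For $R\ge2$ its two ends are the graphs of $h-a\tau(R)$ and $z_j+a\tau(R)$. Multiply the terms $a\tau(R)$ by $\chi(\rho/r_0)$. The bridge then joins $M^{j-1}$ smoothly to the hyperplane $\{z=z_j\}$. By \eqref{E:ind}, the two graphs are at distance $\gtrsim\eta$ from each other, so the result is a $j$-stack with a tubular neighborhood of radius $\gtrsim\eta$.

We claim that on $B_j$, up to the error of order $\e^N$ inherited from $M^{j-1}$,
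\begin{equation}\label{E:H0}
H=O(R^{1-k})=O(\eta^{k-1}\rho^{1-k}).
\end{equation}
For $R\le3$ this follows from Lemma \ref{L:tube}. For $R\ge3$ put $s=a\tau(R)=O(\eta^{k-1}\rho^{2-k})$. This function solves the minimal surface equation in each normal space, and the remaining terms of the equation in Fermi coordinates are $O(\eta^{k-1}\rho^{1-k})$. The derivatives of $h$ are $O(\eta)$, so the terms coupling $h$ and $s$ are $O(\eta|\nabla^2s|+\eta|\nabla s|)=O(R^{-k})$. The cutoff contributes $O(\eta^{k-1})$ where $\rho\ge r_0$. This proves \eqref{E:H0}.

\emph{Step 2: correction.} We displace the stack along a transversal vector field which has normal component $1$ and is vertical on the sheets and for $R\ge3$. Let $\mathcal E$ denote $H$ minus the current multiplier terms $\sum\lambda_i\cdot\zeta_i$. By \eqref{E:H0}, initially
\[
\mathcal E=O(\eta^{k-1}\rho^{-2}\omega_\delta)\qquad\text{for all }\delta_j\in(k-3,k-\tfrac52]\text{ and }\delta_i\in(0,\tfrac12],\ i<j .
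\]
A displacement $w=O(\eta^{k-1}\omega_\delta)$ satisfies $w/\rho=O(\e^{1/2})$, because $\eta^{k-1}\le\e_i^4$ for $i<j$. Also $\rho H=O(\e)$. For such displacements, the linearization of the mean curvature therefore differs from $\Lc$ by a relative error $O(\e^{1/2})$.

Apply Lemma \ref{L:param} to $-\mathcal E$, add the resulting displacement and multipliers, and repeat. Each repetition improves $\mathcal E$ by a factor $\e^\alpha$, with $\alpha$ depending on $\delta$. We stop when the order $\e^N$ is reached for one fixed $\delta$, and call the result $M^j$.

The procedure itself does not depend on $\delta$, so the total displacement satisfies $w=O(\eta^{k-1}\omega_\delta)$ for every $\delta$ above. Letting $\delta_j\to k-3$ and $\delta_i\to0$, and recalling the loss allowed in Definition \ref{D:O}, we obtain
\begin{equation}\label{E:w}
w=O(\eta^{k-1}\rho^{3-k})=O(\eta^2R^{3-k})\ \text{ on }B_j,\qquad w=O(\eta^{k-1}\jx^{-\delta_\infty})\ \text{ elsewhere}.
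\end{equation}
In the same way, $\lambda_i$ changes by $O(\eta^{k-1}\e_i^{-2})=O(\e_i^2)$ for $i<j$. Thus $M^j$ is a $j$-stack with a tubular neighborhood of radius $\gtrsim\eta$.

\emph{Step 3: the new sheet.} Let $\Psi=\eta^{1-k}(h_j-z_j)-U_j$. By \eqref{E:w} and Corollary \ref{C:pot}, $\Psi=O(\e^\alpha\rho^{2-k})$ where $\eta^{1/2}\le\rho\le2\eta^{1/2}$. Up to the error of order $\e^N$, $h_j$ solves the minimal surface equation, whose nonlinear terms are cubic. Hence the Laplacian of $(1-\chi(\rho/\eta^{1/2}))\Psi$ is $O(\e^\alpha\rho^{-k})$ near $\Gamma_j$ and $O(\e^\alpha\rho^{-2-\delta_\infty})$ elsewhere.

Lemma \ref{L:newton}, with $\delta$ close to $k-2$, gives $\Psi=O(\e^\alpha\rho^{2-k})$ on $B_j\cap\{\rho\ge2\eta^{1/2}\}$ and $\Psi=O(\e^\alpha)$ on $S_j$. Since $U_j>0$, this proves \eqref{E:ind}.

\emph{Step 4: the force.} Let $\gamma=\nabla^\perp h(y)$. On $B_j\cap\{R\le R_*\}$, where $R_*=\eta^{-1/4}$, Lemma \ref{L:tube} and \eqref{E:w} give
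\[
\lambda_j\cdot\zeta=H_{\Gamma_j}\cdot\nu'+a^{-1}\Lc_\K\big(\theta\,\nu_z\,\gamma\cdot\xi'\big)+a^{-2}\Lc_\K w'+O(\rho),\qquad w'=O(\eta^2R^{3-k}).
\]
Multiply by $\nu'$ and integrate over $\K\cap\{R\le R_*\}$. The last term contributes $O(\eta R_*^2)=O(\eta^{1/2})$. By Green's identity the term with $w'$ contributes $O(R_*^{2-k})$.

The second term gives a boundary integral on the upper end only. There $\nu'=-R^{1-k}\vartheta$ with $\vartheta=\xi'/R$, and to leading order
\[
\int_{\{R=R_*\}}\Big(\nu'\,\partial_R(\gamma\cdot\xi')-(\gamma\cdot\xi')\,\partial_R\nu'\Big)=-k\int_{\Sph^{k-1}}(\gamma\cdot\vartheta)\,\vartheta=-|\Sph^{k-1}|\gamma .
\]
Thus $\beta_k\lambda_j=\beta_kH_{\Gamma_j}-|\Sph^{k-1}|\gamma/a+O(\e^\alpha)$. Since $2Ta=h-z_j$, this says
\[
\lambda_j=H_{\Gamma_j}-k\frac{\nabla^\perp h}{h-z_j}+O(\e^\alpha)=F_j+O(\e^\alpha),
\]
by \eqref{E:ind} for $M^{j-1}$. This completes the induction, and we set $M(\e,X)=M^L$.

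\emph{Step 5: proof of (ii).} For $R\le3$ the velocity of the parametrization is $Y+O(\eta)$, and $\nu=\nu_\K+O(\eta)$, which gives (ii) there.

For $R\ge3$ the ends of $B_j$ are the graphs of $h-a\tau(R)+w_+$ and $z_j+a\tau(R)+w_-$. The functions $w_\pm=O(\eta^{k-1}\rho^{3-k})$ collect the cutoff and the corrections made at stage $j$ and later. The function $h$ belongs to $M^{j-1}$ and does not depend on $\Gamma_j$.

Differentiate at fixed $x$. The derivative of $w_\pm$ is $O(\eta^{k-1}\rho^{2-k})=O(\eta R^{2-k})$. The derivative of $\rho$ is $-Y\cdot\vartheta+O(\rho)$, so that of $a\tau(\rho/a)$ is $-\tau'(R)\,Y\cdot\vartheta+O(\eta R^{2-k})$. Multiplying by the vertical component of the normal gives (ii).
\end{proof}

We shall twice use the balancing formula. If a hypersurface has horizontal graphical ends converging to hyperplanes at the rate $\jx^{-\delta_\infty}$, with derivatives, then
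\begin{equation}\label{E:bal}
\int H\,\nu\cdot e=0\qquad\text{for every }e\in\R^n .
\end{equation}
Indeed, the horizontal flux of each end through $|x|=r$ is quadratic in the slope. It is thus at most $Cr^{n-3-2\delta_\infty}$, which tends to zero.

\begin{corollary}\label{C:approx}
There is a $G$-invariant $X_\e=O(\e^\alpha)$ such that on $M=M(\e,X_\e)$ we have $\lambda_j=O(\e^N)$ for $j\ge2$, and $|\lambda_1|\le\e^{N-n-1}$.
\end{corollary}

\begin{proof}
Let $\lambda=(\lambda_2,\dots,\lambda_L)$. Starting from $X=0$, replace $X$ by $X-DF(0)^{-1}\lambda(\e,X)$ repeatedly. When $X=O(\e^\alpha)$ we have $D_X\lambda-DF(0)=O(\e^\alpha)$, as an operator on smooth fields losing finitely many derivatives. Each step therefore improves $\lambda$ by $\e^\alpha$, and finitely many steps suffice.

The matrix $\int_M\zeta_1\otimes\nu^{\mathrm{hor}}$, with $\nu^{\mathrm{hor}}$ the horizontal part of $\nu$, equals $\e^n(C\,\mathrm{Id}+o(1))$ for some $C>0$. The bound for $\lambda_1$ now follows from \eqref{E:bal}.
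\end{proof}

\section{The linearized equation on the initial hypersurfaces}\label{S:lin}

Let $M$ be as in Corollary \ref{C:approx}. In exponents, $C$ denotes constants depending only on the tower and not on $N$. We choose an exponent $K$ large in terms of the tower, and then $N$ large in terms of $K$.

Let $\mathcal H$ be the completion of $C_c^\infty(M)$ in the norm $\|\varphi\|^2=\int|\nabla\varphi|^2$. Hardy's inequality on exterior domains of $\R^n$ and on the fibres of the bridges gives $\int\varphi^2\rho^{-2}\lesssim\|\varphi\|^2$. Define
\[
Q(\varphi)=\int|\nabla\varphi|^2-|A|^2\varphi^2,\qquad b(\varphi)=\int\varphi\,\zeta_1\in\R^n,\qquad\widetilde Q=Q+|b|^2 .
\]
The added term removes the kernel coming from horizontal translations. The form $\widetilde Q$ is a compact perturbation of $\|\cdot\|^2$. Let $\mu_1\le\mu_2\le\cdots$ be its eigenvalues below $1$ on $G$-invariant functions.

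A \emph{small eigenfunction} is a $G$-invariant $\varphi$ with $\|\varphi\|=1$ and $\widetilde Q(\varphi,\cdot)=\mu\langle\varphi,\cdot\rangle$ for some $|\mu|\le\e^K$. By averaging over $G$, this identity holds against all test functions, invariant or not.

\subsection*{Small eigenfunctions}

For $f$ compactly supported in $\bigcup B_j$, let $|f|_m$ be the supremum of its admissible spatial derivatives of order at most $m$.

\begin{lemma}[Duality]\label{L:dual}
There is $m$ such that, for small $\e$, every small eigenfunction satisfies
\[
|b(\varphi)|+\sup_{\|v\|=1}|Q(\varphi,v)|\le\e_L^{10n},\qquad\Big|\int\varphi f\Big|\le\e_L^{10n}|f|_m .
\]
\end{lemma}

\begin{proof}
For any variation of $M$ with normal velocity $Z$, the function $\Lc Z$ is the derivative of $H$ minus a tangential derivative of $H$. The latter is of order $\e^{N-C}$.

Apply this first to translations. For a unit $e\in\R^n$ we get $|Q(\varphi,\nu\cdot e)|\le\e^{N-C}$, while $b(\nu\cdot e)=\e^n(Ce+o(1))$. Testing the eigenvalue equation with $\nu\cdot e$ gives $|b(\varphi)|\le\e^{K-C}$. Hence $|Q(\varphi,v)|\le\e^{K-C}\|v\|$, which proves the first inequality.

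For the second we may assume that $f$ is invariant. Iterating Lemma \ref{L:param} with a fixed weight, we solve $\Lc w=f+\sum\lambda'_j\cdot\zeta_j$ up to an error of order $\e^N$. The normal velocity $Z[Y]$ of the family $M(\e,X_\e+sY)$ satisfies
\begin{equation}\label{E:LZ}
\Lc Z[Y]=\sum_j(D_X\lambda_j\,Y)\cdot\zeta_j+\text{an error of order }\e^{N-C}.
\end{equation}
By the iteration used in Corollary \ref{C:approx}, we find an invariant $Y$ with $D_X\lambda_j\,Y=\lambda'_j$ for $j\ge2$, up to an error of order $\e^N$.

All these operations are linear and involve finitely many derivatives of $f$. So there is $m$ such that $u=w-Z[Y]$ satisfies
\[
\Lc u=f+\lambda''\cdot\zeta_1+\mathcal E,\qquad\|u\|+|\lambda''|\le\e^{-C}|f|_m,\qquad\|\rho\,\mathcal E\|_{L^2}\le\e^{N-C}|f|_m .
\]
Then $\int\varphi f=-Q(\varphi,u)-\lambda''\cdot b(\varphi)-\int\varphi\,\mathcal E$, which is at most $\e^{K-C}|f|_m$ in absolute value.
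\end{proof}

Fix $\sigma>0$ with $2\sigma\le\alpha$ and $2\sigma(m+n)\le1$. For a small eigenfunction put $\varphi_j=\chi(\rho/\e^{2\sigma})\varphi$ on $B_j$. When working on one bridge we write $k=k_j$, $\eta=\e_j$, $a=\eta\hat a$, and $v=\eta^{k/2-1}\varphi_j$. Norms $\|\cdot\|_2$ are then taken with respect to $dy\,d\xi$, or $dy$ for functions on $\Gamma_j$. We introduce the model forms
\[
D(v,v')=\int_{\Gamma_j}\hat a^k\int_\K\eta^2\,\nabla^Hv\cdot\nabla^Hv',\qquad V(v,v')=\int_{\Gamma_j}\hat a^{k-2}Q_\K(v,v'),
\]
and the pointwise quantity $[v]=\eta|\nabla^Hv|+|\nabla_\xi v|+|v|/R$. Thus $\|\varphi_j\|$ is comparable to $\|[v]\|_2$. Let $D_j=D(v,v)$ be the energy of $\varphi_j$ along $\Gamma_j$.

\begin{lemma}[Oscillation along the bridges]\label{L:osc}
For small $\e$, every small eigenfunction satisfies
\[
\Big\|\varphi-\sum_j\varphi_j\Big\|\lesssim\e_L^{4n},\qquad\sum_jD_j\ge\e^{\sigma/2}.
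\]
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} Let $\psi_0$ be a cutoff supported where $\rho$ is comparable to $\e^{2\sigma}$, and equal to $1$ for $\e^{2\sigma}\le\rho\le2\e^{2\sigma}$. On this region $(1-\mu)\Delta\varphi+|A|^2\varphi=0$, so interior estimates give $|\psi_0^2\varphi|_m\lesssim\e^{-2\sigma(m+n)}\le\e^{-1}$. Lemma \ref{L:dual} then gives $\int\psi_0^2\varphi^2\lesssim\e_L^{10n-1}$.

Write $\varphi-\sum\varphi_j=\psi_1\varphi$. On the support of $\psi_1$ we have $\rho^2|A|^2=o(1)$. By Hardy's inequality,
\[
\|\psi_1\varphi\|^2\lesssim Q(\psi_1\varphi)=Q(\varphi,\psi_1^2\varphi)+\int|\nabla\psi_1|^2\varphi^2\lesssim\e_L^{10n-2}.
\]
This is the first assertion. Together with Lemma \ref{L:dual} it gives $|Q(\varphi_j,\cdot)|\lesssim\e_L^{4n}\|\cdot\|$. By Lemma \ref{L:tube}, for every test function $v'$ on $B_j$,
\begin{equation}\label{E:model}
|(D+V)(v,v')|\lesssim\e^\sigma\int[v][v']+\e_L^{4n}\|[v']\|_2 .
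\end{equation}

Suppose now that $\sum D_j<\e^{\sigma/2}$ along a sequence $\e\to0$. We show that $\|\varphi_j\|\to0$ for each $j$, which contradicts $\|\varphi\|=1$.

\emph{Step 2: $v$ is close to a fibrewise translation.} Choose $R_1$ comparable to $\e^{2\sigma}/\eta$ so that $\tilde\chi=\chi(R/R_1)$ equals $1$ near the support of $v$. Set
\[
p(y)=\int_\K ve_0,\qquad\Xi(y)=\beta_k^{-1}\int_\K v\zeta,\qquad\psi=v-\tilde\chi\,\Xi\cdot\nu' .
\]
Then $\|\Xi\|_2\lesssim1$ and $\eta^2\|\nabla p\|_2^2+\eta^2\|\nabla^\perp\Xi\|_2^2\lesssim D_j$. For $v'=v-2\tilde\chi pe_0$ we have $|D(v,v')|\lesssim D_j$ and
\[
V(v,v')=\int_{\Gamma_j}\hat a^{k-2}\big(Q_\K(v)+2\kappa_0p^2\big).
\]
By \eqref{E:model}, Lemma \ref{L:cat}(ii), and Hardy's inequality,
\begin{equation}\label{E:psi}
\|[\psi]\|_2\lesssim\e^{\sigma/4}.
\end{equation}
It remains to show that $\|\Xi\|_2\to0$.

\emph{Step 3: a weighted estimate.} Fix $\gamma<\frac12$ so close to $\frac12$ that $\eta^{\gamma-1/2}\le\e^{-\sigma/8}$. Let $\phi=(1-\chi(R/R_0))R^\gamma$, with $R_0$ a large constant. On the ends of $\K$ the constant in Hardy's inequality tends to $(k-2)^2/4>\gamma^2$, and $|A_\K|^2=o(R^{-2})$. Hence
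\[
(D+V)(\psi,\phi^2\psi)=(D+V)(\phi\psi,\phi\psi)-\int\hat a^{k-2}|\nabla_\xi\phi|^2\psi^2\ge c\|R^\gamma[\psi]\|_2^2-C\|[\psi]\|_2^2 .
\]
On the other hand $\Lc_\K\nu'=0$ and $R^\gamma\nu'\in L^2(\K)$, so
\[
|(D+V)(\tilde\chi\,\Xi\cdot\nu',\phi^2\psi)|\lesssim\big(D_j^{1/2}+R_1^{\gamma-k/2}\big)\|R^\gamma[\psi]\|_2 .
\]
Use $v'=\phi^2\psi$ in \eqref{E:model}, and note that $\|R^\gamma[v]\|_2\lesssim1+\|R^\gamma[\psi]\|_2$. With \eqref{E:psi} we obtain $\|R^\gamma[\psi]\|_2\lesssim\e^{\sigma/4}$ and $\|R^\gamma[v]\|_2\lesssim1$.

The supports of $v$ and $\psi$ lie in $R\lesssim1/\eta$. Since $k\ge3$, the $L^2(\K)$ norm of $R^{2-k-\gamma}$ on this region is $\lesssim\eta^{\gamma-1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:CS}
\Big\|\int_\K R^{2-k}[v]\Big\|_2\lesssim\e^{-\sigma/8},\qquad\Big\|\int_\K R^{2-k}[\psi]\Big\|_2\lesssim\e^{\sigma/8}.
\end{equation}
Define $W=\int_\K v\,\nu':\Gamma_j\to\R^n$. As $|\nu'|=R^{1-k}$, the second bound gives $\|W-\beta_k\Xi\|_2\to0$. So $\|W\|_2\lesssim1$, and it suffices to show that $\|W\|_2\to0$.

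\emph{Step 4: $W$ varies slowly.} We claim that
\begin{equation}\label{E:slow}
\|\nabla W\|_2\lesssim\e^{-\sigma/4}.
\end{equation}
This is vacuous if $\Gamma_j$ is finite. Otherwise fix $e\in\R^n$, and let $Z$ be the normal velocity obtained by varying $\Gamma_j$ alone in the direction $e^\perp$. By Proposition \ref{P:formal}(ii), $Z=e\cdot\nu'+O(\rho R^{1-k})$ on $B_j$. By \eqref{E:LZ}, $\Lc Z$ is $O(1)$ and supported in $R\le2$ on $B_j$, up to an error of order $\e^{N-C}$.

For $f\in H^1(\Gamma_j)$, integration by parts gives
\[
Q(\varphi_j,fZ)=\int_M\nabla f\cdot\big(Z\nabla\varphi_j-\varphi_j\nabla Z\big)-f\varphi_j\Lc Z .
\]
The left side is $\lesssim\e_L^{4n-1}\|f\|_{H^1}$, as we see by cutting off $fZ$ at $\rho=r_0$. Divide by $\eta^{k/2+1}$ and use Lemma \ref{L:tube}. The main term on the right is
\[
\int_{\Gamma_j}\hat a^k\,\nabla f\cdot\int_\K(e\cdot\nu')\nabla^Hv .
\]
The errors in the metric and in $Z$ multiply $|\nabla f|R^{1-k}|\nabla_Mv|$ by $O(\rho)$, and $\rho|\nabla_Mv|\lesssim R[v]$. The term containing $\nabla Z$ is $O(|\nabla f|R^{1-k}|v|)$. So each remaining integrand is at most $\e^{-\sigma/8}(|f|+|\nabla f|)R^{2-k}[v]$, up to a constant.

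Finally, $\int_\K(e\cdot\nu')\nabla^Hv$ differs from $\nabla(e\cdot W)$ by at most $C\int_\K R^{1-k}|v|$. By \eqref{E:CS},
\[
\Big|\int_{\Gamma_j}\hat a^k\,\nabla f\cdot\nabla(e\cdot W)\Big|\lesssim\e^{-\sigma/4}\|f\|_{H^1}.
\]
Taking $f=e\cdot W$ proves \eqref{E:slow}.

\emph{Step 5: $W$ has no low frequencies.} Let $\Pi$ be the projection onto the eigenspaces of $-\Delta_{\Gamma_j}$ with eigenvalues at most $\e^{-2\sigma}$, applied to each component. Write the volume form of $B_j$ as $\eta^kJ\,dy\,d\xi$, and let
\[
f=J^{-1}\chi(\rho/\e^{2\sigma})\,\Pi W\cdot\nu' .
\]
Then $\int_M\varphi f=\eta^{k/2+1}\|\Pi W\|_2^2$, and $|f|_m\lesssim\e^{-1}\|\Pi W\|_2$ by the Sobolev embedding. Lemma \ref{L:dual} gives $\|\Pi W\|_2\lesssim\e_L^{n}$. By \eqref{E:slow}, $\|W-\Pi W\|_2\le\e^\sigma\|\nabla W\|_2\to0$. Thus $\|W\|_2\to0$, as required.
\end{proof}

\subsection*{The main Proposition}

\begin{proposition}\label{P:gap}
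For every small $\e_0$ there is $\e\in[\e_0,2\e_0]$ for which no $\mu_i$ lies in $[-\e_0^K,\e_0^K]$.
\end{proposition}

\begin{proof}
Let $t=\log\e$. Identify nearby hypersurfaces $M$ by the flow of an invariant admissible lift of $\partial_t$ which preserves the coordinates $(y,\xi)$ on each $B_j\cap\{\rho\le r_0\}$. Then $\widetilde Q$ and $\|\cdot\|^2$ become smooth families of forms on one Hilbert space, with $t$-derivatives bounded by $\e^{-1}\|\cdot\|^2$. By standard perturbation theory \cite{Ka}, each $\mu_i$ is locally Lipschitz in $t$. Its right derivative equals $\partial_t\widetilde Q(\varphi)-\mu_i\partial_t\|\varphi\|^2$ for some unit eigenfunction $\varphi$ of $\mu_i$.

Suppose that $|\mu_i|\le\e^K$. By Lemmas \ref{L:dual} and \ref{L:osc}, this derivative equals $\sum_j\partial_tQ(\varphi_j)$ up to an error $\lesssim\e_L^n$. In the coordinates $(y,\xi)$, the form $Q$ is $\e_j^{k_j-2}(D+V)$ up to a relative error $O(\rho)$ in the coefficients. By Definition \ref{D:O} this remains true after differentiating in $t$. The metric and the normal connection of $\Gamma_j$, and the function $\hat a$, have $t$-derivatives $O(\e^\alpha)$. Write $\e_j=\e^{m_j}$ with $m_j\ge1$. Differentiating the explicit powers of $\e_j$, we find
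\[
\Big|\partial_tQ(\varphi_j)-m_j\big((k_j-2)(D+V)(v,v)+2D_j\big)\Big|\lesssim\e^\sigma .
\]
By \eqref{E:model}, $|(D+V)(v,v)|\lesssim\e^\sigma$. Lemma \ref{L:osc} now shows that the right derivative of $\mu_i$ is at least $\e^{\sigma/2}$. Consequently, for each $i$, the set of $t\in[\log\e_0,\log2\e_0]$ with $|\mu_i|\le\e_0^K$ is an interval of length $\lesssim\e_0^{K-1}$.

It remains to count the relevant indices $i$. Outside a fixed compact set, $\int|A|^2\varphi^2=o(1)\|\varphi\|^2$ by Hardy's inequality. Cover the rest of $M$, with bounded overlap, by at most $\e^{-C}$ balls of radius a small multiple of $\e_L$. Since $|A|\lesssim1/\e_L$, the Poincar\'e inequality gives $Q(\varphi)\ge\frac12\|\varphi\|^2$ whenever $\varphi$ has mean zero on every ball. So at most $\e^{-C}$ eigenvalues are less than $\frac12$.

The excluded values of $t$ therefore have total measure $\lesssim\e_0^{K-1-C}$, which is less than $\log2$.
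\end{proof}

\section{Main results}\label{S:main}

\subsection*{The gluing theorem}

Regard $\R^n$ as a subset of $\Sph^n$. To a tower we associate the closed manifold
\begin{equation}\label{E:top}
\overline M=\bigcup_{j=0}^L\Big(\Sph^n\setminus\big(\Nc(\Gamma_j)\cup\Nc(\Gamma_{j+1})\big)\Big),\qquad\Gamma_0=\Gamma_{L+1}=\emptyset ,
\end{equation}
where the pieces numbered $j-1$ and $j$ are glued by the identity of $\partial\Nc(\Gamma_j)$.

\begin{theorem}\label{T:glue}
Let a nondegenerate tower in $\R^n$, $n\ge4$, be given. For every small $\e_0$ there are $\e\in[\e_0,2\e_0]$ and a complete, connected, embedded, $G$-invariant minimal hypersurface $\breve M\subset\R^{n+1}$ of finite total curvature. It has $L+1$ ends, asymptotic to the hyperplanes $\{z=z_j\}$, and its compactification is \eqref{E:top}.

If no nonzero Killing field of $\R^n$ is tangent to all the layers, then for small $\e_0$ the group of Euclidean motions preserving $\breve M$ is finite.
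\end{theorem}

\begin{proof}
Choose $\e$ by Proposition \ref{P:gap}. Let $\mathcal X$ and $\mathcal Y$ be the spaces of $G$-invariant functions on $M$ of class $C^{2,1/2}$ and $C^{0,1/2}$, with weights $\jx^{-\delta_\infty}$ and $\jx^{-2-\delta_\infty}$ respectively. Derivatives are measured at the scale $\jx$.

For $f\in\mathcal Y$ we have $\rho f\in L^2$, because $2+2\delta_\infty>n$. So
\[
\Lc w-\zeta_1\cdot b(w)=f
\]
has a unique invariant solution $w\in\mathcal H$, and $\|w\|\le\e^{-K-C}\|f\|_{\mathcal Y}$. Schauder estimates on balls of radius comparable to $\e_L$ control $w$ on compact sets, with a further loss $\e^{-C}$.

On each end, cut off $w$ and regard $\Lc$ as a small perturbation of the Euclidean Laplacian. The latter is invertible both on $\dot H^1$ and between the weighted spaces, and the weighted solution lies in $\dot H^1$. The two solutions therefore agree, and $\|w\|_{\mathcal X}\le\e^{-K-C}\|f\|_{\mathcal Y}$.

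The mean curvature of the normal graph of $w$ is $H_w=H+\Lc w+\mathcal Q(w)$. Here $\|H\|_{\mathcal Y}\le\e^{N-C}$, and for $\|w\|_{\mathcal X},\|w'\|_{\mathcal X}\le\e^C$,
\[
\|\mathcal Q(w)-\mathcal Q(w')\|_{\mathcal Y}\le\e^{-C}\big(\|w\|_{\mathcal X}+\|w'\|_{\mathcal X}\big)\|w-w'\|_{\mathcal X}.
\]
Since $N$ is large in terms of $K$ and $C$, the contraction principle gives $w$ with $\|w\|_{\mathcal X}\le\e^{N-K-C}$ and $H_w=\zeta_1\cdot b(w)$.

Let $\breve M$ be the graph of $w$. Applying \eqref{E:bal} to $\breve M$, as in Corollary \ref{C:approx}, gives $b(w)=0$. Thus $\breve M$ is minimal, and hence smooth. It is embedded and diffeomorphic to $M$, because $w$ is much smaller than $\e_L$ in $C^2$. On the ends $|A|\le C(\e)\jx^{-2-\delta_\infty}$, so the total curvature is finite. The compactification of an $L$-stack is \eqref{E:top} by construction.

For the last assertion, consider the slice of $\breve M$ at height $z_j+c_j\e_j/2$. By \eqref{E:ind} and \eqref{E:w}, it lies in the part of $B_j$ where $R$ is bounded, and it meets every fibre. It therefore converges to $\Gamma_j$ in the Hausdorff sense as $\e_0\to0$.

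The symmetries preserving each end form a subgroup of finite index. They act horizontally and preserve these compact slices, so they form a compact group. If this group were infinite along a sequence $\e_0\to0$, normalized generators of one-parameter subgroups would subconverge to a nonzero Killing field whose flow preserves every $\Gamma_j$.
\end{proof}

\subsection*{Connected sums of products of spheres}

\begin{theorem}\label{T:sums}
Let $n\ge5$, and let $Y$ be $\Sph^n$ or any finite connected sum of products $\Sph^{p_i}\times\Sph^{n-p_i}$ with $1\le p_i\le n-1$. For arbitrarily large $r$ there is a complete embedded minimal hypersurface in $\R^{n+1}$, of finite total curvature and with finite symmetry group, which is diffeomorphic to $Y$ with $r$ points removed.

For $n=4$, every connected sum of copies of $\Sph^2\times\Sph^2$ is the compactification of a complete embedded minimal hypersurface of finite total curvature in $\R^5$.
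\end{theorem}

\begin{proof}
Let $G$ be generated by the reflections in $e_2,\dots,e_n$, and let $\ell$ be the $e_1$-axis. We build a nondegenerate tower from blocks, using Lemma \ref{L:sphere}. Each block begins with a layer consisting of one point of $\ell$. The first block begins at $0$, and each later block begins at the centre of the last sphere of the preceding one. After its initial point, a block continues in one of three ways.
\begin{enumerate}[(a)]
\item One layer, a sphere of dimension $p-1$ about the point, where $2\le p\le n-2$.
\item Two layers: a $2$-sphere $\Sigma$ about the point, and then a meridian $\Sigma_1$ of $\Sigma$ at one of the two points of $\Sigma\cap\ell$.
\item Three layers: $\Sigma$ as before, then the union of the meridians $\Sigma_1,\Sigma_2$ at both points of $\Sigma\cap\ell$, and then a meridian $\Sigma_3$ of $\Sigma_2$ at a point of $\Sigma_2\cap\ell$.
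\end{enumerate}
In (b) and (c) the spheres have dimensions $2$ and $n-3$, which Lemma \ref{L:sphere} allows when $n\ge5$.

A one-point layer performs a connected sum in \eqref{E:top}. So $\overline M$ is the connected sum of the manifolds which formula \eqref{E:top} associates to the sphere layers of the individual blocks. We now identify these.

In case (a) we get the double of $\Sph^n\setminus\Nc(\Sph^{p-1})=D^p\times\Sph^{n-p}$, which is $\Sph^p\times\Sph^{n-p}$.

For the other cases, let $\Sigma'$ be an unknotted sphere and $\Sigma''$ a meridian of it. Then $\Sph^n\setminus\Nc(\Sigma'')$ is the closure of $\Nc(\Sigma')$ with a collar attached, and $\Sph^n\setminus\Nc(\Sigma'\cup\Sigma'')$ is that collar. Hence
\begin{equation}\label{E:cancel}
\big(\Sph^n\setminus\Nc(\Sigma'\cup\Sigma'')\big)\cup_{\partial\Nc(\Sigma'')}\big(\Sph^n\setminus\Nc(\Sigma'')\big)\cong\overline{\Nc(\Sigma')},
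\end{equation}
by a diffeomorphism which is the identity on $\partial\Nc(\Sigma')$. In case (b) the last two pieces thus refill $\Nc(\Sigma)$, and we get $\Sph^n$.

In case (c), $\Sigma_1$ and $\Sigma_2\cup\Sigma_3$ lie in disjoint balls. By \eqref{E:cancel}, the last two pieces form the interior connected sum of $\Sph^n\setminus\Nc(\Sigma_1)$ and $\overline{\Nc(\Sigma_2)}$. If we undo this connected sum, $\Nc(\Sigma_2)$ is refilled and we recover case (b). So the manifold of case (c) is obtained from $\Sph^n$ by one $0$-surgery. It is orientable, because stacks are two-sided, and so it is $\Sph^1\times\Sph^{n-1}$.

All these summands admit orientation-reversing diffeomorphisms, so there is no ambiguity in the connected sum. Blocks (a) and (c) realize $Y$, and blocks (b) increase the number of ends at will. For $n=4$ we use blocks (a) only.

Finally, for $n\ge5$ include, for each pair $2\le i<i'\le n$, a block (b) whose sphere $\Sigma$ spans $\spn(e_1,e_i,e_{i'})$. A Killing field tangent to all layers vanishes at the initial points of the blocks, at least two of which are distinct. It therefore vanishes on $\ell$. It also preserves each plane $\spn(e_i,e_{i'})$, hence each coordinate axis, and so it is zero. Theorem \ref{T:glue} completes the proof.
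\end{proof}

\subsection*{Bridges along an arbitrary submanifold}

For a submanifold $\Gamma\subset\R^n$, let $\mathcal D(\Gamma)$ denote the double of $\Sph^n\setminus\Nc(\Gamma)$.

\begin{theorem}\label{T:any}
Let $n\ge4$, and let $\Gamma\subset\R^{n-1}\subset\R^n$ be any closed submanifold with $1\le\dim\Gamma\le n-3$. There is a complete embedded minimal hypersurface in $\R^{n+1}$, of finite total curvature and with finite symmetry group, whose compactification has $\mathcal D(\Gamma)$ as a connected summand.
\end{theorem}

\begin{proof}
After a translation and a dilation, $\Gamma\subset\Omega$. Apply Theorem \ref{T:glue} to the tower of Proposition \ref{P:any}. The layer $\Gamma_{L-1}$ is finite and spans a hyperplane, so no nonzero Killing field is tangent to it.

Choose a ball in $\R^n$ which contains one copy of $\Gamma$ in $\Gamma_L$ and misses the other copies. Move the points of $\Gamma_{L-1}$ out of this ball by an isotopy avoiding the adjacent layers; this does not change \eqref{E:top}. The parts of the last two pieces of \eqref{E:top} lying over the ball then form $\mathcal D(\Gamma)$ with two balls removed. So $\mathcal D(\Gamma)$ with one ball removed embeds in $\overline M$, and $\mathcal D(\Gamma)$ is a connected summand.
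\end{proof}

\begin{corollary}
Let $n\ge4$ and let $\Lambda\subset\R^{n-2}$ be a finite polyhedron. There is a hypersurface as in Theorem \ref{T:any} such that $\widetilde H_{i-1}(\Lambda;\mathbb Z)$ is a direct summand of $H_i(\overline M;\mathbb Z)$ for $0<i<n$. In particular, if $n\ge6$, any finite abelian group occurs as a direct summand of $H_i(\overline M;\mathbb Z)$ for any prescribed $i$ with $2\le i\le n-3$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the boundary of a smooth regular neighborhood of $\Lambda$ in $\R^{n-2}$. By the Mayer--Vietoris sequence in $\Sph^{n-2}$, $\widetilde H_*(\Lambda)$ is a direct summand of $\widetilde H_*(\Gamma)$.

The double $\mathcal D(\Gamma)$ retracts onto its half $\mathcal W=\Sph^n\setminus\Nc(\Gamma)$. For $0<i<n$, the group $H_i(\mathcal D(\Gamma))$ therefore has the direct summand
\[
H_i(\mathcal D(\Gamma),\mathcal W)\cong H_i(\mathcal W,\partial\mathcal W)\cong H_i(\Sph^n,\Gamma)\cong\widetilde H_{i-1}(\Gamma).
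\]
This proves the first statement.

A Moore space with finite cyclic homology in degree $i-1\ge1$ embeds in $\R^{i+2}$, being an iterated suspension of a $2$-complex in $\R^4$. Disjoint unions of Moore spaces thus give the second statement for $2\le i\le n-4$. The case $i=n-3$ follows from the case $i=2$ by Poincar\'e duality.
\end{proof}

\end{document}
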